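# Earthquakes and Weil–Petersson coordinates for Brownian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brownian surface of genus $g\ge2$ is obtained from a hyperbolic surface, distributed according to the Weil–Petersson measure, by replacing the $4g-4$ ideal triangles of a geodesic lamination with independent random triangles. The resulting law does not depend on the lamination. We deduce a Wolpert formula for Brownian surfaces, their invariance under earthquakes, a construction from Masur–Veech flat surfaces, and exact counting formulas for their closed geodesics.

## 1 Introduction

The Brownian surface of genus $g$ is the scaling limit of uniform bipartite quadrangulations of that genus [BM22]. For $g=0$ it is the Brownian sphere [LG13, Mie13]. Its construction uses the distances to a distinguished point, and says little about closed geodesics.

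Mourichoux [Mou24] identified the tangent plane of the Brownian sphere at a point of a geodesic. This plane is made of two independent halves, and its law is unchanged when one half slides along the other [Mou24, Corollary 6.6]. He observed that this move is an earthquake in the sense of hyperbolic geometry. For hyperbolic surfaces, invariance under earthquakes comes from Wolpert's formula for the Weil–Petersson measure [Wol85], on which Mirzakhani's work rests [Mir07, Mir08]. We show that this analogy comes from an identity of measures.

Fix a closed oriented surface $\Sigma$ of genus $g\ge2$, and set $N=4g-4$. A *marking* of an oriented surface $S$ is an isotopy class of orientation-preserving homeomorphisms $\Sigma\to S$. Let $\mathbf B$ be the law of the Brownian surface with free area (Section 2.1), and let $\widetilde{\mathbf B}$ be obtained by summing over all markings. The Weil–Petersson measure on Teichmüller space is $\mathrm{Vol}_{WP}=\prod d\ell_i\,d\theta_i$ in Fenchel–Nielsen coordinates.

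A *triangle* is a compact geodesic space with a finite measure, homeomorphic to the closed disk, with three marked boundary points called corners. We require each of the three boundary arcs, called sides, to be the only geodesic between its ends. The side lengths can then be written $s+t$, $t+u$, $u+s$ with $s,t,u>0$. We call $s,t,u$ the *legs*. The area of $T$ is denoted by $|T|$.

A geodesic lamination $\lambda$ on $\Sigma$ is *complete* if it is a Hausdorff limit of simple multicurves and its complement consists of $N$ ideal triangles. Let $X$ be a hyperbolic structure on $\Sigma$, and let $T_1,\dots,T_N$ be triangles. The three spikes of each ideal triangle are foliated by horocyclic arcs. Truncate the spikes of the $j$-th ideal triangle at depths equal to the legs of $T_j$, and put $T_j$ in place of the truncated triangle. Then collapse each horocyclic arc in the rest of $X$ to a point. For generic data (Lemma 2.3) this gives a marked surface $X[T_1,\dots,T_N]$. Our main result is the following.

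**Theorem 1.1.** *There is a $\sigma$-finite measure $\mathbf T$ on triangles, not depending on $g$, with the following property. For every complete lamination $\lambda$, $\widetilde{\mathbf B}$-almost every marked surface has a unique generic representation $X[T_1,\dots,T_N]$, and the law of $(X,T_1,\dots,T_N)$ is*
$$2^{3-4g}\;\mathrm{Vol}_{WP}\otimes\mathbf T^{\otimes N}.$$
*Moreover, for all $\beta,s,t,u>0$,*
$$\int e^{-\beta^4|T|/2}\,\mathbf 1_{\{\mathrm{legs}\le(s,t,u)\}}\,\mathbf T(dT)=\frac{\sqrt3}{\beta}\,\frac{\sinh\beta s\,\sinh\beta t\,\sinh\beta u\,\sinh\beta(s+t+u)}{\sinh\beta(s+t)\,\sinh\beta(t+u)\,\sinh\beta(u+s)}.\tag{1.1}$$

The measure $\mathbf T$ is homogeneous of degree $1$ in the unit of length. The exponent $\frac52(g-1)$ in the enumeration of maps therefore splits as $\frac14[(6g-6)+(4g-4)]$. The first term is the dimension of Teichmüller space and the second is the number of triangles.

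Let $t_g$ be the map enumeration constant of (2.1), and set
$$C_g=\frac{2}{t_g\,(g-2)!\,(54\sqrt2)^{g-1}}.$$

**Theorem 1.2.** *Let $P$ be a pants decomposition of $\Sigma$. Almost surely, each curve of $P$ has a unique shortest representative. Under $\widetilde{\mathbf B}$, the lengths and twists have law $2^{3-4g}\prod d\ell_i\,d\theta_i$. The surface is glued from independent pairs of pants, each made of two independent triangles of law $\mathbf T$. In particular, twisting along a simple closed geodesic preserves $\widetilde{\mathbf B}$.*

*Let $k(P)$ be the index of the group generated by the Dehn twists along $P$ in the stabilizer of $P$. For every $L>0$, the unit-area Brownian surface has on average*
$$\frac{C_g}{k(P)}\,\frac{L^{6g-6}}{(6g-6)!}$$
*pants decompositions of the type of $P$ with total length at most $L$.*

Let $\mu_{Th}$ be the Thurston measure on measured laminations, normalized by integral multicurves. Let $\mu_{MV}=\mu_{Th}\otimes\mu_{Th}$ be the Masur–Veech measure on quadratic differentials. For a surface $S$ with length function $\ell_S$, put $\mathcal B(S)=\mu_{Th}\{\ell_S\le1\}$. Mirzakhani's constant $b_g$ is the orbifold integral of $\mathcal B$ over the moduli space of hyperbolic surfaces.

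**Theorem 1.3.** *Under $\mathbf B(dS)\,\mu_{Th}(d\nu)$, the pair $(S,\nu)$ is equivalent to a quadratic differential $\varphi$ of law $4^{-g}\mu_{MV}$, together with an independent triangle of law $\mathbf T$ at each zero. The area of $\varphi$ is $\ell_S(\nu)$. The earthquake flow preserves this measure: it fixes the triangles and acts on $\varphi$ as the Teichmüller horocycle flow.*

*Almost surely, the number of integral multicurves of length at most $L$ is asymptotic to $\mathcal B(S)L^{6g-6}$. For the unit-area surface, $\mathbb E[\mathcal B(S)]=C_g\,b_g$.*

We now turn to earlier work. The closest is that of Bouttier, Guitter and Miermont [BGM22]. Guided by the ideal triangulation of hyperbolic pants, they decomposed planar maps with three tight boundaries into two triangles and three diangles. The idea that such triangles play the role of ideal triangles is theirs. The right-hand side of (1.1) is the scaling function in the three-point function of Bouttier and Guitter [BG08b].

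To our knowledge, no such decomposition was known for closed surfaces. One obstacle is that shortest cycles in a map are not unique and overlap one another, so that the usual choice of leftmost paths is inconsistent.

Fenchel–Nielsen coordinates for metric ribbon graphs were developed in [ABC+20]. A different link with hyperbolic geometry, in which the number of cusps tends to infinity, is studied in [BC25]. Our proof relies on the strong confluence theorem of Miller and Qian [MQ20] and on two results of Mourichoux [Mou24, Mou25]. We do not treat the sphere, the torus or surfaces with boundary.

Section 2 collects preliminaries. Section 3 studies geodesics locally, in the limit and in the discrete maps. Section 4 shows that every complete lamination is realized by a finite train track made of geodesics. In Section 5 we cut quadrangulations along this track and prove Theorem 1.1. Theorems 1.2 and 1.3 are derived in Section 6.

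## 2 Preliminaries

### 2.1 Brownian surfaces

The number of rooted bipartite quadrangulations of genus $g$ with $m$ faces is asymptotic to
$$t_g\,12^m\,m^{5(g-1)/2}\tag{2.1}$$
by [BC86]. Choose one uniformly, divide distances by $(8m/9)^{1/4}$ and give each vertex mass $1/m$. This space converges in the Gromov–Hausdorff–Prokhorov (GHP) sense to the unit-area Brownian surface [BM22], which is homeomorphic to $\Sigma$ [Bet12]. We orient it uniformly at random. Let $\mathbf P_A$ be its law after scaling to area $A$, and set
$$\mathbf B=c_g\int_0^\infty A^{\frac52(g-1)-1}\,\mathbf P_A\,dA,\qquad c_g=\frac{t_g}4\Big(\frac98\Big)^{\frac52(g-1)}.$$

Put $w=w_n=e^{-1/n}/12$ and $a_n=(8n/9)^{1/4}$. Distances will be divided by $a_n$ and areas by $n$. Writing $|Q|$ for the number of faces, we have
$$a_n^{-10(g-1)}\sum_Q\frac{w^{|Q|}}{|\mathrm{Aut}\,Q|}\,\delta_Q\ \longrightarrow\ e^{-|S|}\,\mathbf B(dS).\tag{2.2}$$
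Let $Q_n$ follow the normalized left-hand side. We work along subsequences and use Skorokhod's theorem, so that $Q_n\to S$ almost surely. A *typical* vertex is a term of an i.i.d. uniform sequence, and typical points are the limits of such vertices.

When closed length surfaces converge to a surface of the same genus, there are homeomorphisms between them whose distortion tends to $0$ [Why35, Iva97]. We apply this to $Q_n$ with its faces filled in. These homeomorphisms identify the markings of $Q_n$ and $S$, and they lift to the universal covers $\widetilde Q_n$ and $\widetilde S$. They also show that the rescaled systole of $Q_n$ stays bounded below.

### 2.2 Geodesics in the Brownian sphere

We use the coding by a labelled tree in which labels are, up to a constant, distances to a point $x_*$.

**Proposition 2.1.** *The following hold almost surely in the Brownian sphere.*

1. *[MQ20, Theorem 1.7] Let $\eta:[0,T]\to S$ be a geodesic, $0<s<t<T$ and $\varepsilon>0$. Every geodesic whose ends are close enough to $\eta(s)$ and $\eta(t)$ contains $\eta([s+\varepsilon,t-\varepsilon])$. It is contained in $\eta$, except within distance $\varepsilon$ of its ends.*
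2. *[MQ20, Theorem 1.3] The interior of a geodesic meets any other geodesic in a connected set.*
3. *[LG07, LG10] Typical points are joined by a unique geodesic. Geodesics to $x_*$ are simple geodesics, that is, they follow running minima of the labels along the contour. Suppose two contour times code the same interior point of such a geodesic. Then the labels stay above their common value on one of the two contour intervals between them.*
4. *[Mou24, Proposition 6.8] Let $\eta$ be the geodesic from a typical point to $x_*$. For almost every $t$, every geodesic to $\eta(t)$ joins $\eta$ before its endpoint.*
5. *[Mou25] No point is the origin of three otherwise disjoint geodesics whose pairwise concatenations are all geodesics.*

By (1) and confluence at typical points, geodesics have zero volume.

### 2.3 Maps with geodesic boundaries

A *piece* is a planar map with a distinguished outer face, whose other faces have degree four. Its boundary need not be simple. Its weight is $w$ raised to the number of inner faces.

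A *lens* of length $i$ is a piece bounded by two geodesics of length $i$ with the same ends. A *weak triangle* with legs $s,t,u$ is a piece bounded by three geodesics of lengths $s+t$, $t+u$, $u+s$. These geodesics need not be unique.

Let $R=1+3wR^2$, let $x<1$ solve $x+x^{-1}+1=(wR^2)^{-1}$, and write $[i]=1-x^i$. By [BG08a], lenses of length $i$ have total weight
$$Z_i=R^i\,\frac{[1][i+3]}{[3][i+1]}.$$

To count weak triangles with corners $A,B,C$, label each vertex by $\min(d(A,\cdot)-s,\ d(B,\cdot)-t,\ d(C,\cdot)-u)$. Apply the rules of [Mie09], as is done for lenses in [BG08a]. The result is one of the labelled Y-shaped trees counted in [BG08b], with its three branches extended twice. The first extension is by chains of nonnegative labels, of weights $Z_{s+t}/(Z_sZ_t)$ and its analogues. The second is by descending spines, of weights $Z_s,Z_t,Z_u$. The total weight is therefore
$$W_{s,t,u}=\frac{Z_{s+t}Z_{t+u}Z_{u+s}}{Z_sZ_tZ_u}\cdot\frac{[s+3][t+3][u+3][s+t+u+3]}{[3][s+t+3][t+u+3][u+s+3]}.$$

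We have $R=2-O(n^{-1/2})$ and $x^{a_n}\to e^{-2\beta}$ with $\beta=2^{1/4}$. Let $\mathcal Y(s,t,u)$ be the right-hand side of (1.1) for this $\beta$. Omitting integer parts, we obtain
$$Z_i\sim\tfrac13\,2^i\quad(1\ll i=O(a_n)),\qquad W_{sa_n,ta_n,ua_n}\sim3^{-3/2}\,a_n\,2^{(s+t+u)a_n}\,\mathcal Y(s,t,u).\tag{2.3}$$

**Lemma 2.2.** *Sample a lens of length of order $a_n$ according to its weight. In any interval of levels of length of order $a_n$, the proportion of levels at which the two sides meet tends to $1/3$ in probability.*

*Proof.* The sides meet at level $j$ with probability $Z_jZ_{i-j}/Z_i\to1/3$. They meet at two distant levels $j<k$ with probability $Z_jZ_{k-j}Z_{i-k}/Z_i\to1/9$. Chebyshev's inequality concludes. ∎

Suppose a boundary path of a piece is a geodesic. The union of all geodesics between its ends, with its holes filled, is a lens. We call it the *maximal lens* along the path. Replacing it by another lens of the same length changes no distance in the rest of the piece. Hence, given the rest, it is distributed according to its weight.

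### 2.4 Train tracks

A *track* $\tau$ is a trivalent train track on $\Sigma$ whose complementary regions are *trigons*, that is, disks with three cusps [PH92]. It has $N$ trigons, $3N$ switches and $9N/2$ branches. A *train path* is a smooth path in $\tau$. In the universal cover, two train paths with the same ends coincide, and two train rays with the same limit at infinity eventually coincide. If $\tau$ carries a complete lamination, its trigons correspond to the ideal triangles.

Give each branch $e$ a length $\ell_e>0$, in such a way that every trigon has three positive legs. Let $\Lambda'$ be the lattice of integer vectors $\ell$ for which all trigons have even perimeter. Let $\Lambda\subset\Lambda'$ be the sublattice for which all cycles of $\tau$ have even length. The quotient $\Lambda'/\Lambda$ is $H^1(\Sigma,\mathbb Z/2)$, of order $4^g$.

Moving a switch by one unit stays in $\Lambda$. It changes one leg by one and leaves the other legs fixed. So there are linear coordinates $\ell=(\mathrm{legs},\sigma)$ in which $\Lambda=\mathbb Z^{3N}\times\mathbb Z^{6g-6}$.

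The pair $(\tau,\ell)$ defines a measured foliation $\mathcal F$. Its leaves cross each branch $e$ with transverse measure $\ell_e$, and turn around the cusps inside each trigon.

**Lemma 2.3.** *Let $\lambda$ be complete. The pairs $(\tau,\ell)$, with $\tau$ an isotopy class of tracks carrying $\lambda$, correspond bijectively to a set of pairs $(X,\mathrm{legs})$ of full measure, which we call generic. The track is obtained from $X$ by the truncation and collapse of Section 1. The measure $d(\mathrm{legs})\,d\sigma$ corresponds to $2^{3-4g}\,d(\mathrm{legs})\otimes\mathrm{Vol}_{WP}$.*

*Proof.* By [Thu86, Proposition 4.1], taking the horocyclic foliation is a homeomorphism from Teichmüller space onto the set of measured foliations transverse to $\lambda$. It maps $\mathrm{Vol}_{WP}$ to a multiple of $\mu_{Th}$, with a factor that does not depend on $\lambda$ [SB01, Mir08]. When $\lambda$ contains a pants decomposition, Fenchel–Nielsen coordinates become Dehn–Thurston coordinates, up to shifts of the twists. Integral points then satisfy $2g-3$ independent parity conditions. Hence $\mu_{Th}=2^{3-2g}\,\mathrm{Vol}_{WP}$.

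The foliation $\mathcal F$ of $(\tau,\ell)$ is transverse to $\lambda$, so it determines $X$. Truncating and collapsing gives back $(\tau,\ell)$.

Conversely, almost every $\mathcal F$ is minimal. Each of its leaves then enters a truncated triangle in both directions, and the collapse produces a finite graph. This graph is a track unless two of the $3N$ truncating arcs lie on the same leaf. For fixed $X$, this happens for a null set of legs.

Finally, $\ell\in\Lambda'$ if and only if the legs are integers and $\mathcal F$ is an integral multicurve. The map $\ell\mapsto(\mathrm{legs},\mathcal F)$ is a homogeneous homeomorphism onto an open set. Counting lattice points shows that it sends $d(\mathrm{legs})\,d\sigma$ to $4^{-g}\,d(\mathrm{legs})\otimes\mu_{Th}$. ∎

**Remark 2.4.** Any prescribed legs occur for some track carrying a complete lamination. Take a quadratic differential with simple zeros and no horizontal saddle connection. Slit it along the three horizontal rays at each zero, for the prescribed lengths. Then collapse the segments of a generic transverse direction. If the slits at the first zero are short enough, the other slits being fixed, the closure of the first trigon is an embedded disk.

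## 3 Local behavior of geodesics

### 3.1 Comparison with the sphere

Let $q$ be a typical vertex of $Q_n$. The bijection of [CMS09] encodes $(Q_n,q)$ by a one-face map with labels $l=d(q,\cdot)+l(q)$. Its *core* is what remains after repeatedly erasing leaves. We normalize the labels so that their minimum on the core is $0$. A core vertex at distance $r$ from $q$ yields a non-contractible loop of length at most $2r+O(1)$. So $-l(q)/a_n$ is asymptotically at least half the systole.

Fix $0<\rho<\rho'$. Along each line of descent from the core, erase the subtree rooted at the first vertex of label $-\lfloor\rho a_n\rfloor$. Call the remaining labelled map $\mathcal O_n$. Let $\mathcal D_n$ be the labelled ball of $Q_n$ formed by the vertices with $l\le-\rho'a_n$.

Define $\mathcal D_n^0$ in the same way from an independent planar labelled tree. This tree has weight $w^{\#\mathrm{edges}}$, has root label $0$, and is conditioned to reach $-\rho'a_n$.

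**Lemma 3.1.** *On the event that $\mathcal D_n$ is nonempty, the law of $(\mathcal O_n,\mathcal D_n)$ is contiguous with respect to the law of $(\mathcal O_n,\mathcal D_n^0)$.*

*Proof.* Weighting by the number of vertices, which is of order $n$, does not affect contiguity. After this weighting, and given $\mathcal O_n$, the erased subtrees are i.i.d. with weight $w^{\#\mathrm{edges}}$.

Call such a subtree deep if it reaches $-\rho'a_n$. The successor rule shows that $\mathcal D_n$ is a function of the cyclic sequence of deep subtrees. Given $\mathcal O_n$ and their number $K$, these are i.i.d., with the same law as in the planar case. The variable $K$ is tight, because each deep subtree has of order $n$ edges.

In the planar case, the special Markov property of the Brownian snake shows that the limit of $K$ is a mixed Poisson variable conditioned to be positive. So each value $k\ge1$ has probability bounded below. ∎

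Finitely many balls around typical points, with radii smaller than a fixed fraction of the systole, cover $S$. Hence every almost sure local property of the Brownian sphere holds everywhere in $S$. In particular, Proposition 2.1(1) and (2) hold for short geodesics.

### 3.2 Discrete geodesics have common vertices

**Proposition 3.2.** *Almost surely along a subsequence, the following holds for every short geodesic $\eta$ of $S$. There are vertices $v_n$ of $Q_n$ such that any sequence of geodesics converging uniformly to $\eta$ passes through $v_n$ for large $n$.*

*Proof.* For $\varepsilon>0$, let $\delta_n$ be the largest $\delta$ with the following property: each geodesic of length $\lfloor\varepsilon a_n\rfloor$ has a vertex lying on all geodesics at uniform distance less than $\delta a_n$ from it. By compactness, the statement amounts to the tightness of $1/\delta_n$ for each $\varepsilon$. By Lemma 3.1, it is enough to consider planar maps.

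*Step 1.* Let $p,q$ be typical. A *left chain* is a geodesic to $q$ that turns as far left as possible at each step. These are the successor chains of Schaeffer's bijection based at $q$.

Consider two left chains whose starting vertices converge to the same interior point $z$ of $[p,q]$. By Proposition 2.1(3), the labels stay above their starting values, up to $o(a_n)$, on one of the two contour intervals between them. So the chains merge after $o(a_n)$ steps. By reflection, the same holds for right chains.

A discrete geodesic to $q$ that converges to $[z,q]$ is squeezed between the left and right chains launched from any of its vertices. Therefore, away from $z$ and $q$, a vertex common to one left chain and one right chain lies on all such geodesics.

*Step 2.* We show that these common vertices become dense. Cut the map open along the left chain from a corner of $p$. On the right bank, take the maximal lens between two vertices at fixed macroscopic positions. With probability tending to one, it does not meet the other bank. On this event, replacing it by another lens changes neither the distances outside it nor the chain. So Lemma 2.2 applies to it. By Step 1, its second side is a right chain, except near its ends.

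Call a vertex lying on all geodesics from $p$ to $q$ a *pivot* of $(p,q)$. We have proved that pivots become dense in $[p,q]$. We have also proved that a pivot of $(p,q)$ converging to an interior point of $[p,q]\cap[p',q]$ is a pivot of $(p',q)$ for large $n$.

*Step 3.* We use the crossing configuration of [MQ20]. Parametrize $\eta$ by $[0,1]$. Choose typical points $p_1,p_2$ near $\eta(0.1)$, one on each side of $\eta$. Choose $q_1,q_2$ similarly near $\eta(0.9)$. By Proposition 2.1(1), the four geodesics $[p_i,q_j]$ contain $\eta([0.2,0.8])$. By Step 2, the four pairs have a common pivot $v_n$ near $\eta(0.5)$.

Let $\xi_n\to\eta$. A path from $p_1$ to $p_2$ through $v_n$, made of two geodesics, crosses $\xi_n$. So $\xi_n$ contains a vertex $y$ of a geodesic from some $p_i$ to $v_n$. Likewise it contains a vertex $y'$ of a geodesic from $v_n$ to some $q_j$. The portion of $\xi_n$ between $y$ and $y'$ can be substituted into a geodesic from $p_i$ to $q_j$. It therefore contains $v_n$. ∎

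### 3.3 Absence of coincidences

**Lemma 3.3.** *Almost surely, the following holds. Let $a,b,c$ be geodesics of $S$ issued from a point $z$ and otherwise disjoint. Suppose that $a\cup c$ and $b\cup c$ are geodesics. Then $a\cup b$ is not a geodesic near $z$, and no fourth geodesic from $z$ is disjoint from $a,b,c$ outside $z$.*

*Proof.* It is enough to work in the sphere. The first claim is Proposition 2.1(5).

For the second, Proposition 2.1(1) shows that, near $z$, the paths $a\cup c$ and $b\cup c$ are parts of geodesics to a common typical point. We may take this point to be $x_*$. Two simple geodesics then merge at $z$, so $z$ is coded by a local minimum of the labels. Such a time is a leaf of the tree. Hence $z$ has the minimal label in one of the subtrees above some rational height.

Given the tree below that height, these subtrees form a Poisson measure. By Mecke's formula, we may assume that the surface is obtained from a sphere $S'$ by grafting an independent snake excursion $\omega$ at some point. This operation slits $S'$ along a geodesic to $x_*$, down to the level $\min\omega$, and inserts the slice coded by $\omega$ [LG13, BM17]. The apex of the slice is $z$, and its sides are $a$ and $b$ near $z$.

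A fourth geodesic inside the slice would be part of a geodesic to $x_*$, hence simple. It would join a side before $z$, because $\omega$ attains its minimum only once.

A fourth geodesic outside the slice is also a geodesic of $S'$. Indeed, any competing path in $S'$ can be made to follow the slit geodesic until its last visit to it. Given $S'$, the level of $z$ has a density. So this case contradicts Proposition 2.1(4). ∎

**Lemma 3.4.** *Almost surely, the following holds. Let $\eta,\eta'$ be locally geodesic paths in $S$. Assume that both are closed, or that they agree near their initial point and near their final point. If some arc is visited exactly once by $\eta$ and never by $\eta'$, then their lengths differ.*

*Proof.* Subdivide $\eta$ finely at times $t_i$, and choose typical points $p_i$ very close to $\eta(t_i)$. By Proposition 2.1(1),
$$d(p_i,p_{i+2})-d(p_i,p_{i+1})=t_{i+2}-t_{i+1}+e_{i+2}-e_{i+1},$$
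where $e_i$ depends only on $p_i$ and on $\eta$ near $t_i$. Sum over $i$, and do the same for $\eta'$, using the same points near the ends. Equality of the lengths would give a relation
$$\sum_k\pm\,d(x_k,y_k)=0\tag{3.1}$$
between typical points. Moreover, there would be a point $z$ of the given arc lying on exactly three of the geodesics $[x_k,y_k]$, with signs $+,+,-$.

Choose typical points $u,v$ close to $\eta$, just before and just after $z$. Then choose a typical point $q$ much closer to $z$. Set $\kappa=\frac12(d(q,u)+d(q,v)-d(u,v))$. By Proposition 2.1(1), each of the three geodesics through $z$ satisfies
$$d(x_k,y_k)=d(x_k,q)+d(y_k,q)-2\kappa=l(x_k)+l(y_k)-2\,(l(q)+\kappa).$$

We can make these choices, and pick rationals $\rho<\rho'$, so that two conditions hold. First, $u$ and $v$ lie well inside the ball $\{l\le-\rho'\}$. Second, all the points $x_k,y_k$, and all the other geodesics $[x_k,y_k]$, lie in the component of $\{l>-\rho\}$ that contains the core.

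The discrete counterpart of this component is determined by $\mathcal O_n$. So (3.1) says that the discrete version of $l(q)+\kappa$ is within $o(a_n)$ of a function of $\mathcal O_n$ and of marked vertices in it. On the other hand, $l(q)+\kappa$ is computed from $\mathcal D_n$ and $u,v$, and its limit is negative.

In the free Brownian sphere, $l(q)+\kappa$ is homogeneous of degree one. By scaling, its law has no atom outside $0$. Lemma 3.1 now shows that the event has probability zero. Only countably many choices were involved. ∎

## 4 Brownian surfaces cut along a train track

### 4.1 Gluing triangles

Given $(\tau,\ell)$ and triangles with the corresponding legs, glue one triangle into each trigon. With the quotient metric and the sum of the measures, this gives a marked surface. Under Lemma 2.3, it is $X[T_1,\dots,T_N]$. We say that $\tau$ is *geodesic* in a marked surface $S$ if $S$ has this form.

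**Lemma 4.1.** *In the universal cover of such a surface, the following hold.*

1. *There is an equivariant $1$-Lipschitz map $\Pi$ to a real tree that is isometric on train paths. Conversely, a path with ends on $\tau$ on which $\Pi$ is isometric is a train path. In particular, a train path is the only geodesic between its ends.*
2. *Let $\xi$ be a bi-infinite geodesic whose projection lies in a finite graph. If $\xi$ has the same limit points as a train path, it is this train path.*

*Proof.* (1) Take the tree dual to the lift of $\mathcal F$. Train paths are transverse to $\mathcal F$, so they map isometrically to it. The boundary of a triangle with corners $A,B,C$ maps onto a tripod with legs $s,t,u$.

Send a point $x$ of the triangle with $d(A,x)<s$ to the first leg, at distance $s-d(A,x)$ from the center. Do the same for $B$ and $C$, and send all other points to the center. The three open balls are disjoint, so this extension is $1$-Lipschitz.

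Suppose that $\Pi$ is isometric on an excursion into the interior of a triangle, with ends $x,y$. If $x$ and $y$ lie on one side, that side is not the unique geodesic between its corners. Otherwise, say $x\in AB$ and $y\in AC$, with $d(A,x)\le d(A,y)$. If $d(A,x)\le s$, then $A\to x\to y\to C$ is a geodesic. If $d(A,x)>s$, then $B\to x\to y\to C$ is a geodesic. Both contradict uniqueness.

So the path stays in $\tau$. It cannot turn around a cusp, because $\Pi$ folds the two sides there.

(2) Define the defect of a subpath as its length minus the distance between the images of its ends. The defect is superadditive. It is bounded, because $\xi$ stays at bounded distance from the train path.

Paths made of two consecutive edges of the finite graph have finitely many possible defects. So all but finitely many of those along $\xi$ have defect zero. By (1), both ends of $\xi$ are train rays, and so they merge with the given train path. Apply (1) once more to the middle part. ∎

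The lemma and its proof also hold when the triangles are replaced by metric graphs whose three sides are unique geodesics.

### 4.2 Every complete lamination is realized

**Proposition 4.2.** *Almost surely, there is a finite graph $\Gamma\subset S$ containing the projections of all bi-infinite geodesics of $\widetilde S$. For every marking and every complete lamination $\lambda$, exactly one geodesic track carries $\lambda$. It is a subgraph of $\Gamma$.*

*Proof.* Fix a small $r$. By compactness and Proposition 2.1(1), the middle thirds of all geodesics of length $3r$ are covered by finitely many geodesic arcs. By Proposition 2.1(2), their union $\Gamma$ is a finite graph. Uniqueness of the track follows from Lemma 4.1(2).

*Construction.* Let $\alpha_k$ be simple multicurves converging to $\lambda$. On an orientable surface, shortest simple closed curves lift to bi-infinite geodesics [FHS82], so they lie in $\Gamma$. Each $\alpha_k$ has a shortest realization in $\Gamma$ without crossings [CL07]. After passing to a subsequence, all these realizations use the same edges and the same turns at vertices.

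If two used turns at a vertex share a half-edge, Lemma 3.3 shows that the vertex is a trivalent switch. At any other vertex the used turns are disjoint, and we pull them slightly apart. We obtain a smooth branched graph $\tau$ carrying every $\alpha_k$. Each side of each complementary region is followed by a strand of $\alpha_k$, so it lifts to a geodesic.

*The regions are trigons.* A disk with at most one cusp would give a contractible geodesic loop. A disk with two cusps would give two local geodesics of equal length that agree near their ends. A smooth annulus would give two closed local geodesics of equal length.

Such a region has index zero, so it is not the only region, since $\chi(\Sigma)<0$. Hence some branch separates it from another region and appears exactly once on its boundary. This contradicts Lemma 3.4.

All regions thus have negative index. So $\tau$ is a train track, and it carries the limit $\lambda$ of the $\alpha_k$ [PH92]. Since $\lambda$ is complete, all regions are trigons.

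*No turns were pulled apart.* Otherwise, two boundary points of a lifted trigon would have the same image $z$ in $\widetilde S$. They cannot lie on one side, which is a geodesic. So two sides leaving the same cusp both reach $z$, after the same distance. Following the first up to $z$ and then the second gives a geodesic. Its turn at $z$ shares a half-edge with a used turn, and $z$ has degree at least four. This contradicts Lemma 3.3.

*The trigons are triangles.* Extend the three sides of a lifted trigon to bi-infinite geodesics along $\alpha_k$. A path between two points of the closed trigon can be pushed back across these geodesics without becoming longer. So the closed trigon is geodesically convex, and $S$ is the metric gluing of its trigons.

A second geodesic between two corners cannot enter the interior, by Lemma 3.4. It cannot be the union of the other two sides, by Lemma 3.3. Finally, $\tau$ has zero volume. ∎

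For a track $\tau$ carrying a complete lamination, let $\mu_\tau$ be the law of $(\ell,T_1,\dots,T_N)$ under $e^{-|S|}\widetilde{\mathbf B}$, restricted to the event that $\tau$ is geodesic. We view triangles in the Polish space of compact measured spaces with three marked points. It remains to compute $\mu_\tau$.

## 5 Convergence results

### 5.1 Decomposition of quadrangulations

A *discrete triangle* is a piece with a simple boundary and three marked boundary vertices, each side being the only geodesic between its ends.

A *fork* is a piece with four marked corners $o,v,c,v'$, in this cyclic order. The boundary paths from $v$ and $v'$ to $o$ are geodesics. The boundary paths from $v$ and $v'$ to $c$ are initial parts of geodesics to $o$. The *arms* of the fork have lengths $d(c,o)$, $d(c,v)$ and $d(c,v')$. The fork is *reduced* if, at each of the three tips $o,v,v'$, the two boundary paths have no other common vertex. Any fork can be reduced by removing a lens at each tip.

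A *decomposition of type $\tau$* of a marked quadrangulation consists of:

- a reduced fork at each switch, with $o$ on the large branch;
- a lens of positive length along each branch, joining two tips;
- a discrete triangle in each trigon, with its corners at the points $c$.

The length $\ell_e$ is the length of the lens plus those of the two adjacent arms. Conversely, any pieces with matching lengths glue to a marked quadrangulation. It is bipartite exactly when $\ell\in\Lambda$.

Collapse each lens onto a segment, using the distance to one of its ends. A geodesic from $c$ to $o$ separates $v$ from $v'$ in a fork, so $d(v,v')=d(v,c)+d(c,v')$. We can therefore collapse each fork onto a tripod with center $c$, by the formula in the proof of Lemma 4.1. Together these maps give a $1$-Lipschitz homotopy equivalence from $Q$ to the quadrangulation $Q'$ obtained by gluing the triangles along $(\tau,\ell)$.

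**Lemma 5.1.** *Let $\lambda$ be complete. A marked quadrangulation has at most one decomposition whose type carries $\lambda$.*

*Proof.* Consider two such decompositions, with lifted triangles $T$ and $T'$ corresponding to the same ideal triangle. Extend the sides of $T'$ to bi-infinite paths along the three leaves, with a common tail at each corner. These paths are geodesics, by Lemma 4.1(1) and the collapse for the second decomposition.

Now apply the defect argument of Lemma 4.1(2) to these paths. Use the collapse for the first decomposition, composed with $\Pi$. It shows that each path runs through forks and lenses of the first decomposition, along the train path of the corresponding leaf. So the three paths enclose $T$, that is, $T\subset T'$. By symmetry, $T=T'$. The corners agree too, since a corner is the only vertex of $\partial T$ lying on both train paths.

The triangles determine the rest. Branches correspond to pairs of sides that meet. Because the forks are reduced, the lens on a branch lies between the first and last common vertices of these two sides. ∎

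**Lemma 5.2.** *Suppose that $Q_n\to S$ as in Section 3, and that $\tau$ is geodesic in $S$ for some marking. For large $n$, $Q_n$ has a decomposition of type $\tau$. Its rescaled lengths and triangles converge to those of $S$, and its arms are $o(a_n)$.*

*Proof.* Fix a small $\varepsilon$. On each half-branch, take the vertex given by Proposition 3.2 for the segment between distances $\varepsilon$ and $2\varepsilon$ from the switch.

By Lemma 4.1(1), discrete geodesics whose ends converge to two points of a lifted train path converge to that path. They therefore pass through all the chosen vertices on the way. Consequently, along a train path of bounded length, any concatenation of geodesics between consecutive chosen vertices is a geodesic.

Let $G_n$ be the union of all these geodesics. Its portions along branches and around switches meet only at the chosen vertices. These vertices lie on the outer boundary of each portion, because the geodesics continue beyond them.

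Fill the holes of each portion. A portion along a branch becomes a lens. A portion around a switch becomes a fork, with $c$ the first meeting point of the two inner extreme geodesics.

One face of $G_n$ remains in each trigon, and its three sides are geodesics. Any other geodesic between two of its corners would belong to $G_n$. The route along the other two sides is macroscopically longer. So this face is a discrete triangle. We then reduce the forks.

The lifted triangles are geodesically convex, as in Proposition 4.2. By Lemma 5.1, the decomposition does not depend on $\varepsilon$ for large $n$. Letting $\varepsilon\to0$ shows that the arms are $o(a_n)$ and that the triangles converge in the Hausdorff sense. Their measures converge because $\tau$ has zero volume. ∎

### 5.2 The product structure

Choose $\varepsilon_n\to0$ so slowly that the arms in Lemma 5.2 are at most $\varepsilon_na_n$ with probability tending to one. We may do so simultaneously for countably many tracks, markings and genera.

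Let $\mu_{\tau,n}$ be the measure on rescaled configurations $(\ell,T_1,\dots,T_N)$ defined as follows. Give weight $a_n^{-10(g-1)}w^{|Q|}$ to each marked bipartite quadrangulation having a decomposition of type $\tau$ with arms at most $\varepsilon_na_n$.

Define $y_n=\sum w^{|Y|}2^{-(\text{total arm length})}$, the sum being over reduced forks $Y$ with arms at most $\varepsilon_na_n$. Define a measure on rescaled discrete triangles by
$$m_n=a_n^{-1}\,3^{-9/2}\,y_n^3\sum_Tw^{|T|}\,2^{s+t+u}\,\delta_T,$$
where $s,t,u$ are the legs of $T$ before rescaling.

By (2.3), the forks and lenses compatible with a given $\ell$ have total weight
$$(1+o(1))\,y_n^{3N}\,3^{-9N/2}\,2^{\sum_e\ell_e}.$$
This is uniform when $\ell/a_n$ stays in a compact subset of the positive orthant. The sum $\sum_e\ell_e$ equals the sum of all legs. By Lemma 5.1, different choices of pieces give different marked maps. Hence, on such compact sets and in the coordinates $(\sigma,T_1,\dots,T_N)$,
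$$\mu_{\tau,n}=(1+o(1))\,\Big(a_n^{-(6g-6)}\sum_{\sigma\in a_n^{-1}\mathbb Z^{6g-6}}\delta_\sigma\Big)\otimes m_n^{\otimes N}.\tag{5.1}$$

**Lemma 5.3.** *Fix a configuration $(\ell,T_1,\dots,T_N)$ made of triangles and positive lengths. It has a neighborhood $U$ such that $\mu_{\tau,n}(f)\to\mu_\tau(f)$ for all bounded continuous $f$ supported in $U$. If the closure of the first trigon is embedded, $U$ may be chosen to constrain only the legs of $T_1$.*

*Proof.* By (2.2), $\mu_{\tau,n}(f)$ is, up to a convergent constant, the expectation of a sum of values of $f$ over the markings of $Q_n$. Only markings in which a fixed filling family of curves has bounded rescaled length contribute. For a given $S$, there are finitely many of them.

Choose a complete lamination carried by $\tau$. Apply Proposition 4.2, Lemma 5.2 and Lemma 5.1 to each of these markings. This shows that the sum converges in probability to the corresponding sum for $S$. It remains to bound the number of nonzero terms by a constant, for $U$ small and $n$ large.

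If this were impossible, there would be maps whose configurations converge to the given one, with more and more contributing markings. The sides of their triangles converge, since the limiting sides are unique geodesics. Gluing along finitely many geodesic segments is continuous [BM22, Section 3]. So the collapsed maps $Q'$ converge to the glued surface.

By Section 2.1, the maps $Q'$ have a bounded number of free homotopy classes of bounded length. Collapsing does not increase lengths, so the same holds for $Q$. The classes of the filling family determine the marking up to a bounded number of choices. This is a contradiction.

For the last claim, collapse the first triangle of $Q'$ to a point as well. The resulting spaces converge to a surface of genus $g$, whatever that triangle is, and the same argument applies. ∎

**Proposition 5.4.** *There is a measure $\mathbf T$ on triangles, homogeneous of degree $1$, such that*
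$$\mu_\tau=d\sigma\otimes\big(e^{-|T|}\mathbf T\big)^{\otimes N}\quad\text{on }\{\ell>0\}$$
*for every track $\tau$ carrying a complete lamination, in every genus. The law of the legs under $m_n$ converges vaguely on $(0,\infty)^3$ to their law under $e^{-|T|}\mathbf T$.*

*Proof.* Let $T$ be a triangle. By Remark 2.4, there is a configuration in which all $N$ triangles equal $T$. Apply (5.1) and Lemma 5.3 to $h(\sigma)\prod_jf(T_j)$, where $f\ge0$ is supported near $T$. We find that $m_n(f)^N$ converges, and hence so does $m_n(f)$.

If the limit is positive for some $f$, vary one factor only. This shows that the limit of $m_n$ near $T$ is a multiple of a marginal of $\mu_\tau$. In particular, it is a measure carried by triangles. Otherwise the limit near $T$ is zero.

These local limits patch together into a $\sigma$-finite measure, which we write as $e^{-|T|}\mathbf T$. It does not depend on $g$, because $m_n$ does not. Now (5.1) and Lemma 5.3 give the product formula near every configuration, hence everywhere.

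By Proposition 4.2, $\mathbf T\ne0$. Since $\widetilde{\mathbf B}$ is homogeneous of degree $10(g-1)$ and $d\sigma$ of degree $6g-6$, the measure $\mathbf T$ has degree $1$. In particular, its support is invariant under scaling.

Finally, fix legs $(s,t,u)$. By Remark 2.4 and scaling, they occur as the legs of an embedded first trigon, in a configuration whose other triangles lie in the support of $\mathbf T$. The last claim of Lemma 5.3, together with (5.1), gives the convergence of the law of the legs near $(s,t,u)$. ∎

### 5.3 The law of the legs

**Lemma 5.5.** *Formula (1.1) holds.*

*Proof.* By homogeneity we may take $\beta=2^{1/4}$. Divide the weights of weak triangles with legs $(s,t,u)a_n$ by $3^{-3/2}a_n2^{(s+t+u)a_n}$. By (2.3), their total weight then tends to $\mathcal Y(s,t,u)$.

Take a discrete triangle with rescaled legs in $I_\varepsilon=[\varepsilon,s-\varepsilon]\times[\varepsilon,t-\varepsilon]\times[\varepsilon,u-\varepsilon]$. Attach a reduced fork with short arms at each corner, a lens along each side, and a lens at the free tip of each fork. With suitable lengths, this gives a weak triangle with legs $(s,t,u)a_n$.

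The construction is injective, since the inner triangle is the region enclosed by the innermost geodesics. By (2.3), the weak triangles so obtained have normalized weight $(1+o(1))\,m_n(\mathrm{legs}\in I_\varepsilon)$. By Proposition 5.4, the left-hand side of (1.1) is at most $\mathcal Y$, at least at continuity points. In particular it is finite.

For the converse, sample a weak triangle with corners $A,B,C$. Apply Lemma 2.2 to the maximal lens along each side. With high probability, each side has pivots of density $1/3$ in every macroscopic interval.

Let $c_A$ be the vertex farthest from $A$ that lies both on a geodesic from $A$ to $B$ and on one from $A$ to $C$. Put $s_0=s-d(A,c_A)/a_n\ge0$, and define $t_0,u_0$ in the same way. If $(s_0,t_0,u_0)\in I_\varepsilon$, the pivots cut the weak triangle into the pieces above, as in Lemma 5.2. Here we take $\varepsilon_n$ to decrease slowly enough. Two cases remain.

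*Case $s_0<\varepsilon$.* Consider a pivot of $(A,B)$ lying before some pivot of $(A,C)$, itself before $c_A$. It lies on all geodesics from $A$ to $c_A$, hence on both sides issued from $A$. So it cuts the weak triangle into a lens and a smaller weak triangle. There are at least $\varepsilon a_n/4$ such vertices for which the new first leg lies in $[\varepsilon a_n,2\varepsilon a_n]$. Summing over them bounds the normalized weight of this case by $C\sup_{s'\le2\varepsilon}\mathcal Y(s',t,u)+o(1)=O(\varepsilon)+o(1)$.

*Case $s_0>s-\varepsilon$, with $t_0,u_0\ge\varepsilon$.* Attach a lens of length $a_n$ at each corner. This multiplies the normalized weight by $3^{-3}+o(1)$, and with high probability the result decomposes as above. So the weight of this case is asymptotically at most $27$ times the $e^{-|T|}\mathbf T$-mass of the set of triangles whose first leg lies in $[s-\varepsilon,s]$ and whose other legs are at most $t$ and $u$. This mass tends to $0$ with $\varepsilon$, for all but countably many $s$.

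The other legs are treated in the same way. So (1.1) holds on a dense set, and everywhere by monotonicity and the continuity of $\mathcal Y$. ∎

### 5.4 Proof of Theorem 1.1

By Proposition 4.2, almost every marked surface has exactly one geodesic track carrying $\lambda$. By Lemma 2.3, it therefore has exactly one generic representation $X[T_1,\dots,T_N]$.

By Proposition 5.4, the law of its configuration is the sum, over the tracks carrying $\lambda$, of the measures $d\sigma\otimes\mathbf T^{\otimes N}$. By (1.1), the legs have an absolutely continuous law under $\mathbf T$. Lemma 2.3 then identifies this sum with $2^{3-4g}\,\mathrm{Vol}_{WP}\otimes\mathbf T^{\otimes N}$. ∎

## 6 Properties of Brownian surfaces

### 6.1 Fixing the area

Let $s,t,u\to\infty$ in (1.1). We find that the area has law $\kappa_0\,A^{-3/4}\,dA/\Gamma(1/4)$ under $\mathbf T$, with $\kappa_0=\sqrt3\cdot2^{-5/4}$. Under $\mathbf T^{\otimes N}$, the total area thus has law $\kappa_0^N\,A^{g-2}\,dA/(g-2)!$.

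We disintegrate Theorem 1.1 with respect to the area, using the identity $2^{3-4g}\kappa_0^N/(c_g\,(g-2)!)=C_g$.

**Corollary 6.1.** *For the marked unit-area Brownian surface, the law of $(X,T_1,\dots,T_N)$ is the product of $C_g\,\mathrm{Vol}_{WP}$ and a probability measure. Under the latter, the areas of the triangles have the Dirichlet law with parameters $(\frac14,\dots,\frac14)$.*

### 6.2 Proof of Theorem 1.2

In each pair of pants, add three leaves that join distinct boundary components and spiral to the left. The resulting lamination $\lambda$ is a limit of twists of a multicurve along $P$, so it is complete.

The curves of $P$ are carried by the geodesic track. By Lemma 4.1, their train paths are the unique shortest representatives. Their lengths are the intersection numbers with the horocyclic foliation, which are their hyperbolic lengths in $X$.

Perform the substitution and collapse of Section 1 separately in each hyperbolic pair of pants. This gives a length space, possibly with one-dimensional parts, that depends only on the three boundary lengths and on two triangles.

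Each collapsed arc of $X$ is a finite concatenation of collapsed arcs of the pants. So $X[T_1,\dots,T_N]$ is the gluing of these spaces with the Fenchel–Nielsen twists of $X$. Theorem 1.1 gives the asserted law, which is invariant under translation of any twist.

The Dehn twists along $P$ preserve $\lambda$ and the triangles, and they act by $\theta_i\mapsto\theta_i+\ell_i$. By Corollary 6.1, the expected number of pants decompositions in the statement is
$$\frac{C_g}{k(P)}\int_{\sum\ell_i\le L}\prod_{i=1}^{3g-3}\ell_i\,d\ell_i=\frac{C_g}{k(P)}\,\frac{L^{6g-6}}{(6g-6)!}.\qquad∎$$

### 6.3 Proof of Theorem 1.3

By Proposition 4.2, $S$ has finitely many geodesic tracks. Every multicurve lies in a complete lamination, so the cones of measures carried by these tracks cover all measured laminations. On each cone, Lemma 4.1 gives $\ell_S(\nu)=\sum_e\nu(e)\,\ell_e$ for multicurves.

Hence $\ell_S$ extends to a positive, homogeneous, piecewise linear function. The counting asymptotics follow from the definition of $\mu_{Th}$.

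For $\mu_{Th}$-almost every $\nu$, the support is complete. Apply Theorem 1.1 to it, and let $\mathcal F$ be the horocyclic foliation of $X$. Then $\ell_S(\nu)=i(\nu,\mathcal F)=\ell_X(\nu)$.

The correspondence $(S,\nu)\leftrightarrow(X,\nu,T_1,\dots,T_N)$ is equivariant under the mapping class group. This group acts on the triangles by permuting them and rotating their corners, and both operations preserve $\mathbf T^{\otimes N}$. Passing to the quotient, Corollary 6.1 gives
$$\mathbb E[\mathcal B(S)]=C_g\int\mu_{Th}\{\ell_X\le1\}\,d\mathrm{Vol}_{WP}(X)=C_g\,b_g.$$

The pair $(\nu,\mathcal F)$ determines a quadratic differential $\varphi$ of area $i(\nu,\mathcal F)$, whose zeros correspond to the ideal triangles. Since $2^{3-4g}\,\mathrm{Vol}_{WP}=4^{-g}\mu_{Th}$, its law is $4^{-g}\mu_{MV}$, and the triangles are independent of it. To recover $S$, slit $\varphi$ along the three horizontal rays at each zero, for lengths equal to the legs. Then insert the triangles and collapse the vertical segments.

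Define the earthquake of $S$ along $\nu$ by applying the hyperbolic earthquake to $X$ and keeping the triangles. For a weighted multicurve, Theorem 1.2 shows that this is the operation of cutting $S$ along its closed geodesics and sliding. By [Mir08], the map $(X,\nu)\mapsto\varphi$ conjugates the hyperbolic earthquake flow to the horocycle flow, which preserves $\mu_{MV}$. This completes the proof. ∎
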